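# A uniform Tits alternative for $\mathrm{Out}(F_n)$

Claude

*Autonomous unpublished manuscript*

## Contents

1. Introduction
2. Preliminaries
3. Filling laminations
4. Finding loxodromic elements
5. Approximate expansion factors
6. The uniform alternative

## 1. Introduction

A group satisfies a *uniform Tits alternative* if every subset that does not generate a virtually solvable subgroup has two words of uniformly bounded length that freely generate a free group. For finitely generated linear groups, E. Breuillard and T. Gelander [BG] obtained a bound independent of the generating set, and Breuillard [Bre] obtained one depending only on the dimension. J. Mangahas [Man] proved the corresponding theorem for mapping class groups, building on work of K. Fujiwara [Fuj].

M. Bestvina, M. Feighn and M. Handel proved that a subgroup of $\mathrm{Out}(F_n)$ either contains a free group of rank two or is virtually abelian [BFH1], [BFH2], [BFH3]. Their free subgroups are generated by high powers, with no bound on the exponents. We prove the uniform statement.

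THEOREM 1.0.1. *For each $n\ge2$ there is $N=N(n)$ with the following property. If $\Sigma$ is any subset of $\mathrm{Out}(F_n)$, then either $\langle\Sigma\rangle$ is virtually abelian, or two words of length at most $N$ in $\Sigma\cup\Sigma^{-1}$ form a basis of a free subgroup of rank two.*

Since $\mathrm{Aut}(F_n)$ embeds in $\mathrm{Out}(F_{n+1})$, the theorem also holds for $\mathrm{Aut}(F_n)$.

COROLLARY 1.0.2. *A finitely generated subgroup of $\mathrm{Out}(F_n)$ that is not virtually abelian has exponential growth rate at least $3^{1/N(n)}$ with respect to every finite generating set. The same holds in $\mathrm{Aut}(F_n)$ with $N(n+1)$ in place of $N(n)$.*

Even the corollary answers an open question; see Remark 4.2 of R. Kropholler, R. Lyman and T. Ng [KLN]. Uniform exponential growth of the whole group $\mathrm{Out}(F_n)$ follows from its action on homology [AAS]. The closest earlier result on subgroups is E. Bering's uniform independence theorem for pairs of linearly growing automorphisms [Ber].

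The dependence of $N$ on $n$ cannot be removed (Proposition 6.2.1). Our proof gives no explicit value for $N(n)$. It also does not decide whether suitable *powers* of two given elements always commute or generate a free group.

To obtain uniformity we work in an ultrapower of $\mathrm{IA}_n(\mathbb Z/3)$, the kernel of the action on $H_1(F_n;\mathbb Z/3)$. A subgroup of the ultrapower is called *small* if no two of its elements are a free basis in almost every coordinate. We prove by induction on $n$ that small groups are abelian. There are two main steps, both concerning the free splitting graph.

PROPOSITION 4.3.1. *A small nonabelian group contains an element that acts loxodromically on the free splitting graph.*

The idea is to insert powers of one element, with generic exponents from a bounded range, between suitably chosen group elements. Each inserted power forces a path in the graph either to be long or to visit a prescribed set of splittings. No splitting belongs to many of these sets.

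A loxodromic element does not suffice for ping-pong, because its axis may overlap the axes of its conjugates for a long time. Hyperbolicity alone cannot overcome this, as the uniform alternative fails for groups acting on trees [BF]. The second step, Proposition 5.0.1, treats long overlaps. Bestvina, Feighn and Handel constructed an expansion factor homomorphism on the stabilizer of an attracting lamination [BFH1, Corollary 3.3.1]. We construct a substitute for groups that preserve a lamination only to large finite depth. It is nontrivial on loxodromic elements and trivial on commutators, which contradicts the first step.

Several ingredients have earlier sources. The lower bound for translation lengths in Corollary 3.2.3 is due to M. Handel and L. Mosher [HM4]. We reprove it, using a relative of their filling paths, because we need the finer Proposition 3.2.1. The unfolding of subsection 3.3 is a combinatorial form of the sphere surgery of Whitehead and Hatcher [Hat]. The twisting number in subsection 4.2 is a variant of the relative twist of M. Clay and A. Pettet [CP].

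## 2. Preliminaries

2.1. *Free factor systems.* Write $F=F_n$ and $\mathrm{IA}=\mathrm{IA}_n(\mathbb Z/3)$. We use the terminology of [BFH1] for free factor systems, including the order $\sqsubset$, the meet $\wedge$ and the complexity. A system is *proper* if it differs from $\{[F]\}$; it may be empty. It *carries* a subgroup if that subgroup is conjugate into one of its components.

A nontrivial subgroup carried by two systems is carried by their meet. Complexity is strictly monotone, so there is a bound $b=b(n)$ for the length of strictly increasing chains [BFH1, §2.6]. Thus any collection of subgroups has a smallest system carrying it, called its *support*.

If an element of $\mathrm{IA}$ fixes the conjugacy class of a free factor $A$, then the outer automorphisms it induces on $A$ and on $F/\langle\!\langle A\rangle\!\rangle$ are again trivial on mod 3 homology. We use the following results.

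**(F1)** A conjugacy class of free factors that is periodic under an element of $\mathrm{IA}$ is fixed by it [HM3, Theorem II.3.1].

**(F2)** If $\phi,\psi\in\mathrm{IA}$ and $\phi^k=\psi^k$ for some $k\ge1$, then $\phi=\psi$ [Gue, Theorem 1.1].

**(F3)** Solvable subgroups of $\mathrm{Out}(F)$ are virtually abelian [BFH3]. Abelian subgroups have rank at most $2n-3$ [CV].

**(F4)** Suppose that $\phi\in\mathrm{IA}$ has no attracting lamination and preserves a free factor system $\mathcal F$. Then $\phi$ has a topological representative $f:G\to G$ with an invariant filtration $\emptyset=G_0\subset\dots\subset G_K=G$ such that $\mathcal F$ is realized by some $G_r$, every vertex of each $G_i$ has valence at least two in $G_i$, and $G_i=G_{i-1}\cup E_i$ for a single edge $E_i$ with $f(E_i)=v_iE_iu_i$ and $u_i,v_i\subset G_{i-1}$ [BFH1, Proposition 5.7.5 and Corollary 5.7.6].

2.2. *Free splittings.* A *free splitting* is a nontrivial minimal simplicial $F$-tree with trivial edge stabilizers. Each edge partitions $\partial F$ into two nonempty clopen sets, called *halfspaces*. We let $\mathrm{Out}(F)$ act on the left, so that the halfspaces of $\phi x$ are the images of those of $x$ under a representative of $\phi$.

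For a proper free factor system $\mathcal F$, the vertices of the graph $\mathcal{FS}(\mathcal F)$ are the free splittings, up to equivariant homeomorphism, in which $\mathcal F$ is elliptic. Two are adjacent if one collapses to the other. Put $\mathcal{FS}=\mathcal{FS}(\emptyset)$, with metric $d$. A morphism of trees is *optimal* if it has at least two gates at every point. An attracting lamination *fills* if no proper free factor carries it.

**(F5)** The graphs $\mathcal{FS}(\mathcal F)$ are connected and hyperbolic. Folding paths guided by optimal morphisms are reparametrized quasigeodesics. The constants depend only on $n$. If $\mathcal F$ is the vertex group system of a one-edge splitting, then $\mathcal{FS}(\mathcal F)$ is bounded. See [HM1] and [Hor, Theorem 2.1 and Remark 2.2].

**(F6)** An element is loxodromic on $\mathcal{FS}$ if and only if it has a filling attracting lamination [HM2, Theorem 1.1].

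**(F7)** (Bounded cancellation [BFH4, Lemma 3.1].) Let $u$ be an equivariant map from the universal cover of a marked graph to a metric free splitting. Suppose that the images of a set of representatives of the edge orbits have total length $V$. Then $u([a,a'])$ lies in the $V$-neighborhood of $[u(a),u(a')]$ for all $a,a'$.

2.3. *Isometries of hyperbolic graphs.* Translation length always means stable translation length.

**(F8)** There is $R=R(\delta)$ with the following property. If $\Sigma$ is a finite set of isometries of a $\delta$-hyperbolic graph and no element of $\Sigma\cup\Sigma^2$ is loxodromic, then some vertex is moved at most $R$ by every element of $\Sigma$ [BF, Theorem 1.4].

We also need the usual ping-pong lemma in the following form (compare [Fuj]).

LEMMA 2.3.1. *Given $\delta,\varepsilon>0$ there is $D$, and for every $K$ there is $N$, such that the following holds. Let $\phi,\psi$ be isometries of a $\delta$-hyperbolic graph with the same translation length $\tau\ge\varepsilon$. Then either $\phi^N,\psi^N$ are a basis of a free group or, after possibly inverting $\psi$, there is a vertex $o$ with*
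$$d(o,\phi o)\le\tau+D,\qquad d(\phi^io,\psi^io)\le D\quad(|i|\le K).$$

*Proof.* Join the fixed points at infinity of each isometry by a $(1,O(\delta))$-quasigeodesic, its axis. The $i$th power acts on the axis as a translation by $i\tau$, up to an error $O(\delta)$ independent of $i$. If the projection of one axis to the other has diameter greater than $(2K+1)\tau+O(\delta)$, then the axes fellow travel over a length $2K\tau$, and we take $o$ in the middle. Otherwise ping-pong applies once $N\tau$ exceeds a fixed multiple of $(2K+1)\tau+\delta$. $\square$

2.4. *Ultrapowers.* Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$, and write ${}^*X$ for the ultrapower of $X$. In Sections 4 and 5 and subsection 6.1, automorphisms, elements and subgroups of $F$, free factor systems, splittings and paths are sequences of such objects. A property such as being loxodromic is understood to hold in almost every coordinate, and earlier results are applied coordinatewise. The groups denoted by $H$ are arbitrary subgroups of the ultrapower.

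A number is *standard* if it is given by a constant sequence, and *limited* if its absolute value is bounded by a standard number. A limited number $t$ has a standard part $\mathrm{st}(t)$.

*Definition* 2.4.1. A subgroup of an ultraproduct of groups is *small* if it contains no pair $a=(a_i)$, $a'=(a_i')$ such that $a_i,a_i'$ are a basis of a free group of rank two for almost every $i$.

Subgroups of small groups are small. So are their images under homomorphisms defined coordinatewise, because a free basis lifts to a free basis. A small subgroup of an ultraproduct of free groups is abelian.

LEMMA 2.4.2. *A virtually solvable subgroup $H$ of ${}^*\mathrm{IA}$ is abelian.*

*Proof.* By (F2), elements of $\mathrm{IA}$ with commuting nonzero powers commute. By induction on derived length it therefore suffices to treat metabelian $H$.

Let $\phi,\psi\in H$. In almost every coordinate, the conjugates of $[\phi,\psi]$ by words of length at most $2n$ in $\phi,\psi$ commute. Work in such a coordinate, and let $A_j$ be generated by the conjugates by words of length at most $j$. By (F3), $A_j$ has finite index in $A_{j+1}$ for some $j<2n$. By (F2), the two groups have the same centralizer $C$ in $\mathrm{IA}$.

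Conjugation by $\phi^{\pm1}$ or $\psi^{\pm1}$ carries $A_j$ into $A_{j+1}$, so $\phi$ and $\psi$ normalize $C$. The center of $C$ contains $[\phi,\psi]$. Thus $\langle\phi,\psi\rangle$ is metabelian in this coordinate, and it is abelian by (F3) and (F2). $\square$

In particular, finite index subgroups and derived subgroups of a nonabelian subgroup of ${}^*\mathrm{IA}$ are nonabelian.

## 3. Filling laminations

No ultrapowers occur in this section. We fix $\phi\in\mathrm{Out}(F)$ with a filling attracting lamination $\Lambda$. A *leaf* is a pair of points of $\partial F$ that projects to a generic line of $\Lambda$.

3.1. *Tiles.* We begin with a train track map that has a bounded number of edges.

LEMMA 3.1.1. *The lamination $\Lambda$ is the only filling lamination of $\phi$. There are an integer $p=p(n)$, an automorphism $\Phi$ representing $\theta=\phi^p$, a free splitting $S$ with all valences at least three, and a map $f:S\to S$ taking vertices to vertices, such that $f(gx)=\Phi(g)f(x)$ and:*

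1. *Each leaf $\ell$ is realized by a bi-infinite line in $S$, which $f$ maps homeomorphically onto $\Phi\ell$.*
2. *For each edge $e$, the path $f(e)$ crosses every orbit of edges at least twice.*
3. *Every finite subpath of a leaf lies in $f^k(e)$ for some $k$ and $e$.*

*Proof.* Take a relative train track map for $\phi$. Since $\Lambda$ fills, it belongs to the top stratum. This stratum is aperiodic, since otherwise each of its laminations would lie in a proper subgraph. Uniqueness follows from [BFH1, Corollary 3.1.11].

Collapse the lower strata in the universal cover. We obtain a free splitting $S^0$ and a map $f_0$ that is monotone on leaves. By [BFH1, Lemmas 3.1.8 and 3.1.10]:

(R) Every finite subpath of a leaf has a translate in every sufficiently long subpath of any leaf.

Call vertices of valence at least three *natural*. In each arc between consecutive natural vertices, equivariantly collapse all edges but one. Each vertex of the quotient $S^1$ is the image of exactly one natural vertex, and a line through the former passes through the latter. Thus $f_0$ induces a map on the vertices of $S^1$, whose linear extension $f_1$ is weakly monotone on leaves.

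For each $k$, the map $f_1^k$ is at bounded distance from the map induced by $f_0^k$. For suitable $k$ it therefore at least doubles the length of all long subpaths of leaves, so some edge has unbounded iterates. Collapse the invariant subforest of edges with bounded iterates, and call the result $S$. All its valences are at least three, so it has at most $3n-3$ orbits of edges.

By (R), every edge of $S$ has unbounded iterates under the induced map, and some iterate crosses every orbit. This gives (1) and (3), and shows that the transition matrix is primitive with eigenvalue greater than one. A power bounded in terms of $n$ then satisfies (2). $\square$

Give $S$ the Perron–Frobenius metric for which $S/F$ has volume one. Then $f$ stretches edges by a factor $\lambda\ge2$, and edge lengths lie in $[2/\lambda,1]$.

A *segment* is a finite edge path in a leaf. A *$k$-tile* is a path $f^k(e)$; its length lies in $[2\lambda^{k-1},\lambda^k]$. Each $(k+1)$-tile contains two edge-disjoint translates of every $k$-tile. Each leaf is a concatenation of $k$-tiles, so a segment $\alpha$ contains at least $|\alpha|\lambda^{-k}-2$ edge-disjoint $k$-tiles.

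*Definition* 3.1.2. Let $P,Q$ be disjoint nonempty open subsets of $\partial F$. An edge of a free splitting $y$ *separates* $(P,Q)$ if one of its halfspaces contains $P$ and the other contains $Q$. These edges form a finite, possibly empty, path $y[P,Q]$. We say that $y$ separates $(P,Q)$ if this path is nonempty.

For an edge path $\alpha$ in $S$, let $P(\alpha)$ be the halfspace behind its first edge and $Q(\alpha)$ the halfspace beyond its last edge. To *separate $\alpha$* is to separate this pair. For $\Psi\in\mathrm{Aut}(F)$ put
$$\Psi_\#\alpha=S[\Psi P(\alpha),\Psi Q(\alpha)],\qquad \Psi_\#\emptyset=\emptyset .$$
Up to translation, this depends only on the outer class of $\Psi$.

We use three properties throughout.

(a) The operation $\Psi_\#$ preserves inclusions. Also $\mathrm{id}_\#\alpha=\alpha$ and $\Psi_\#\Psi'_\#\alpha\subset(\Psi\Psi')_\#\alpha$.

(b) No edge of any splitting separates two edge-disjoint subpaths of a path in $S$.

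(c) If $\alpha$ is a segment and $i\ge0$, then $\Phi^i_\#\alpha$ contains each edge of $f^i(\alpha)$ at distance greater than $\lambda^i$ from its endpoints.

Property (a) follows from the definitions. For (b), suppose that $\alpha_1$ precedes $\alpha_2$. Then $P(\alpha_1)\subset P(\alpha_2)$, and $P(\alpha_2)$ meets $Q(\alpha_1)$ because valences are at least three. Property (c) is (F7) applied to $f^i$.

3.2. *The level of a splitting.* Define $\mathrm{lev}(y)$ to be the least $k\ge0$ such that $y$ separates every $k$-tile. Thus $\mathrm{lev}(S)=0$. If $y$ separates one $k$-tile, then $\mathrm{lev}(y)\le k+1$.

PROPOSITION 3.2.1. *The level is finite, and there is $C=C(n)$ such that $|\mathrm{lev}(x)-\mathrm{lev}(y)|\le C\,d(x,y)$ for all $x,y\in\mathcal{FS}$.*

*Proof.* A *coloring* is an equivariant map from the set of edges of $S$ to the set of vertices of some free splitting. Let $\mathcal K_j$ be the collection of colorings that are constant on each $j$-tile. Then $\mathcal K_{j+1}\subset\mathcal K_j$.

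*Step* 1 ($\mathcal K_J$ is empty for some $J$ bounded in terms of $n$). Write $e\sim_je'$ if $e$ and $e'$ have the same color for every member of $\mathcal K_j$. These $F$-invariant equivalence relations increase with $j$. A coloring lies in $\mathcal K_j$ exactly when it is constant on $\sim_j$-classes.

The stabilizer of a class is an intersection of free factors, and hence is a free factor. Two nested invariant relations coincide if they induce the same partition of the set of edge orbits and the corresponding classes have the same stabilizers. So each strict increase either merges two blocks of this partition or raises the rank of one of at most $3n-3$ stabilizers. It follows that $\mathcal K_J=\mathcal K_{J+1}$ for some bounded $J\geq 1$.

Suppose that $\mathcal K_j=\mathcal K_{j+1}$ and $\chi\in\mathcal K_{j+1}$. Assign to each edge $e$ the $\chi$-color of $f(e)$. After twisting the action on the target by $\Phi$, this is a coloring in $\mathcal K_j$, and hence in $\mathcal K_{j+1}$. Therefore $\chi\in\mathcal K_{j+2}$.

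By induction, a coloring in $\mathcal K_J$ is constant on every tile, and hence on every leaf. The edges of a given color $v$ form finitely many orbits under the stabilizer of $v$. So this stabilizer, which is a proper free factor, carries a leaf. This is impossible because $\Lambda$ fills.

*Step* 2 (collapses). Let $z$ collapse to $y$. Clearly $\mathrm{lev}(z)\le\mathrm{lev}(y)$. Suppose that $\mathrm{lev}(z)=k$. For each edge $e$ of $S$ choose an edge $m(e)$ of $z$ separating $f^k(e)$, with $m(ge)=\Phi^k(g)m(e)$.

If some $m(e)$ survives in $y$, then $\mathrm{lev}(y)\le k+1$. Otherwise the images of the $m(e)$ in $y$ define a coloring, after twisting by $\Phi^k$. By Step 1, some tile $f^J(e_0)$ contains edges $e,e'$ of different colors. Both $m(e)$ and $m(e')$ separate $f^{k+J}(e_0)$, and so does every edge between them. One of those edges survives in $y$. Hence $\mathrm{lev}(y)\le k+J+1$, and connectivity of $\mathcal{FS}$ completes the proof. $\square$

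Put $S_i=\theta^iS$. For $i\ge0$, the map $f^i$ can be read as an $F$-equivariant map $S_i\to S$.

LEMMA 3.2.2. (1) *Let $y\to S$ be an equivariant map for which the images of representatives of the edge orbits have total length $V$. If $\mathrm{lev}(y)>0$, then $V\ge\lambda^{\mathrm{lev}(y)-2}$.*

(2) *For $i\ge0$ we have $i\le\mathrm{lev}(S_i)\le i+2$.*

*Proof.* (1) Let $T$ be the universal cover of a marked graph that collapses to $y$, and let $\alpha\subset S$ have length greater than $2V$. By (F7), the convex hulls of $P(\alpha)$ and $Q(\alpha)$ in $T$ map into the $V$-neighborhoods of the two half-trees at the ends of $\alpha$. Their images in $y$ are therefore disjoint, and $y$ separates $\alpha$. Apply this to a $(\mathrm{lev}(y)-1)$-tile that $y$ does not separate.

(2) The upper bound follows from (1). Suppose that $S_i$ separates every $(i-1)$-tile, so that $\Phi^{-i}_\#$ is nonempty on these tiles. Let $\beta$ be a segment with $s$ edges. Then $f^i(\beta)$ contains $2s$ edge-disjoint $(i-1)$-tiles, and by (b) the path $\Phi^{-i}_\#f^i(\beta)$ has at least $2s$ edges.

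Extend $\beta$ along a leaf to a segment $\beta'$ by adding length between 2 and 3 at each end. By (c), $f^i(\beta)\subset\Phi^i_\#\beta'$. By (a), $\Phi^{-i}_\#f^i(\beta)\subset\beta'$. This is impossible for large $s$. $\square$

COROLLARY 3.2.3. *There is $\varepsilon=\varepsilon(n)>0$ such that every element with a filling lamination has translation length at least $\varepsilon$ on $\mathcal{FS}$.*

*Proof.* We have $d(S,\phi^{pi}S)\ge i/C$. $\square$

3.3. *Unfolding.* The next lemma does not involve $\Lambda$. Its trees may have vertices of valence two, and its folds are simplicial.

LEMMA 3.3.1. *Let $T$ be the universal cover of a marked graph without valence-one vertices, and let $x$ be a one-edge splitting. There is a sequence of folds $T_r\to\dots\to T_0=T$ such that:*

1. *The composition is optimal, and $d(T_r,x)$ is bounded in terms of $n$.*
2. *Suppose that $x$ does not separate $(P,Q)$. Let $\beta$ be a subpath of $T_i[P,Q]$ that is both preceded and followed in $T_i[P,Q]$ by a subpath crossing every orbit of edges. Then $\beta$ maps injectively into $T[P,Q]$.*

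*Proof.* Fix a halfspace $X$ of $x$. Say that $X$ *crosses* an edge if $X$ and its complement each meet both halfspaces of that edge. Since $X$ is clopen, it crosses only finitely many edges of $T_i$.

If it crosses any, choose a crossed edge $e$ with an endpoint $v$ beyond which no edge is crossed. Let $U$ be the halfspace of $e$ on the side of $v$. Every other direction at $v$ has its halfspace in $U_+=U\cap X$ or in $U_-=U\setminus X$, and both cases occur. Equivariantly split $v$ into $v_\pm$ according to this partition, and split $e$ into edges $e_\pm$ joining $v_\pm$ to the other endpoint. This defines $T_{i+1}$. The edges $e_\pm$ have halfspaces $U_\pm$, all other edges keep their halfspaces, and folding $e_+$ with $e_-$ recovers $T_i$.

The process terminates. Indeed, $X$ crosses neither of $e_\pm$. Any translate $Y$ of $X$ is nested with $X$; by symmetry under taking complements, suppose that $Y\subset X$. Then $Y$ does not cross $e_-$, and it crosses $e_+$ only if it crosses $e$. Summing over translates shows that the number of edges crossed by $X$ decreases.

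Stop at the first index $s$ for which either $X$ crosses no edge of $T_s$, or some edge of $T_s$ lies on no axis of an element elliptic in $x$. In the first case $T_s$ and $x$ have a common refinement. In the second, the vertex groups of $x$ are elliptic in a one-edge collapse of $T_s$. In either case $d(T_s,x)$ is bounded, by (F5). Put $r=\max(s-1,0)$.

A line through a folded turn has its endpoints separated by a translate of $X$. So axes of elements elliptic in $x$ map injectively at every stage. If $r>0$, these axes cover $T_r$. This proves (1).

For the same reason, $T_{i+1}[P,Q]$ contains no folded turn, and so maps injectively to $T_i$. Each of its interior edges maps into $T_i[P,Q]$. This needs checking only for translates of $e_\pm$. If $e_+$ is interior, then one of $P,Q$ lies in $U_+$. The other lies beyond an edge, different from $e_-$, at the common endpoint of $e_\pm$, and so is disjoint from $U$. Thus $e$ separates $(P,Q)$.

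Each fold therefore loses at most one edge at each end. Since $T_i$ has more than $i$ orbits of edges, (2) follows. $\square$

## 4. Finding loxodromic elements

*Throughout this section we assume inductively that small subgroups of ${}^*\mathrm{IA}_m(\mathbb Z/3)$ are abelian for $m<n$.*

4.1. *Generic exponents.* We first isolate a criterion that applies to both polynomial and exponential growth.

*Definition* 4.1.1. Let $\phi\in{}^*\mathrm{IA}$ fix the conjugacy class of a nontrivial finitely generated subgroup $A$ of $F$. A *gauge* for $(\phi,A)$ is a $\phi$-invariant pseudometric $\rho$, defined on the splittings in which $A$ is not elliptic, with two properties:

- $\rho(x,y)\le1$ when $x$ and $y$ are adjacent.
- For some standard $\varepsilon>0$, we have $\rho(x,\phi^Nx)\ge\varepsilon|N|$ for all $x$ and $N$.

PROPOSITION 4.1.2. *Suppose that $H\le{}^*\mathrm{IA}$ preserves a proper free factor system $\mathcal F$, that $\phi\in H$, and that $(\phi,A)$ has a gauge. If no proper $H$-invariant free factor system carries both $\mathcal F$ and $A$, then some element of $H$ is loxodromic on $\mathcal{FS}(\mathcal F)$.*

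*Proof.* Call a proper system $\mathcal A$ *admissible* if $\mathcal F\sqsubset\mathcal A$. A family of systems *covers* a set of conjugacy classes if each class is carried by a member of the family.

*Step* 1 (the orbit $O=H[A]$ has no finite admissible cover). Suppose that it has one. Discard members that carry no element of $O$. Whenever the elements of $O$ carried by a member $\mathcal A$ are covered by finitely many strictly smaller admissible systems, replace $\mathcal A$ by those systems. This process terminates because chains are bounded.

Let $\mathcal A$ be a member of the final cover of maximal complexity, and let $h\in H$. The elements of $O$ carried by $h\mathcal A$ are covered by the systems $h\mathcal A\wedge\mathcal A'$, with $\mathcal A'$ in the cover. Translating by $h^{-1}$ shows that these cannot all be strictly smaller than $h\mathcal A$. So $h\mathcal A\sqsubset\mathcal A'$ for some $\mathcal A'$, and equality holds by the choice of $\mathcal A$.

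Thus $\mathcal A$ has a finite orbit, and it is $H$-invariant by (F1). It carries a translate of $A$, and hence carries $A$. This contradicts the hypothesis.

*Step* 2 (words in general position). Let $R$ be the constant of (F8) for the graphs $\mathcal{FS}(\mathcal F)$. Choose standard integers $m>b(R+1)$ and $K>m(2R/\varepsilon+1)$. Given $g_1,\dots,g_m\in H$ and exponents $N_1,\dots,N_m\in\{1,\dots,K\}$, put
$$w_k=g_1\phi^{N_1}\cdots g_k\phi^{N_k},\qquad A_k=w_{k-1}g_kA,\qquad w_0=1 .$$

Choose the $g_k$ successively so that the following holds for all choices of exponents: if the support of $\mathcal F$ together with a subset of $\{A_1,\dots,A_{k-1}\}$ is proper, then it does not carry $A_k$. This asks that $g_kA$ avoid finitely many admissible systems, so it is possible by Step 1.

Since chains have length at most $b$, an admissible system carries at most $b$ of the $A_k$. In particular, at most $b$ of them are elliptic in any one vertex of $\mathcal{FS}(\mathcal F)$.

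*Step* 3 (counting exponents). Suppose that $H$ has no loxodromic element. By (F8), some vertex $x$ is moved at most $R$ by all $K^m$ elements $w_m$. Fix the exponents, and join $x$ to $w_mx$ by a path with at most $R+1$ vertices. By Step 2, some $A_k$ is elliptic in none of these vertices. Translating the path by $(w_{k-1}g_k)^{-1}$ gives
$$\rho(y,\phi^{N_k}z)\le R,\qquad\text{where}\quad y=(w_{k-1}g_k)^{-1}x,\quad z=g_{k+1}\phi^{N_{k+1}}\cdots g_m\phi^{N_m}x .$$

Neither $y$ nor $z$ depends on $N_k$. With the other exponents fixed, two values of $N_k$ satisfying this inequality differ by at most $2R/\varepsilon$. Every tuple of exponents satisfies it for some $k$, so
$$K^m\le m(2R/\varepsilon+1)K^{m-1}.$$
This contradicts the choice of $K$. $\square$

4.2. *Polynomial growth.* A polynomially growing element twists about some element $c\in F$, and this twisting provides a gauge. The difficulty is that $c$ might lie in an invariant free factor. We exclude this by passing to the third derived subgroup.

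Let $A$ be a nontrivial proper free factor, with $F=A*A'$. Its normal closure $\mathcal N$ is the free product of the groups $gAg^{-1}$, $g\in A'$. Let $\pi:\mathcal N\to A$ be the identity on $A$ and trivial on the other factors. Thus
$$\pi(gag^{-1})=1\qquad(a\in A,\ g\notin\mathcal N).$$

If an automorphism $\Psi$ is the identity on $A$ and on $F/\mathcal N$, then $\pi\circ\Psi=\pi$. Consequently, for each $g\in F$, the formula
$$\delta_g(\Psi)=\pi\bigl(g\,\Psi(g)^{-1}\bigr)$$
defines a homomorphism from the group of all such $\Psi$ to $A$.

LEMMA 4.2.1. *Suppose that $H\le{}^*\mathrm{IA}$ is small and fixes $[A]$. Then each element of $H'''$ has a representative $\Psi$ that is the identity on $A$ and on $F/\mathcal N$ and satisfies $\delta_g(\Psi)=1$ for all $g\in F$.*

*Proof.* By induction, $H'$ has trivial image in $\mathrm{Out}(A)$ and in $\mathrm{Out}(F/\mathcal N)$. Let $\hat H$ consist of the representatives of elements of $H'$ that are the identity on $A$. The kernel of $\hat H\to H'$ consists of conjugations by central elements of $A$, and these commute with all automorphisms fixing $A$ pointwise. A free group of rank two has trivial center, so $\hat H$ is small.

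The group $\hat H$ acts on the free group $F/\mathcal N$ by inner automorphisms, so its image there is abelian. Hence $\hat H'$ acts trivially on $F/\mathcal N$. Likewise $\delta_g(\hat H')$ is abelian for each $g$, so $\delta_g(\hat H'')=1$. This holds for every sequence $g$. Therefore, for a given $\Psi\in\hat H''$, it holds for all elements of $F$ in almost every coordinate. Finally, $\hat H''$ maps onto $H'''$. $\square$

PROPOSITION 4.2.2. *A small nonabelian subgroup $H$ of ${}^*\mathrm{IA}$ contains an element with an attracting lamination.*

*Proof.* Suppose not. Let $\mathcal F$ be a maximal proper $H$-invariant free factor system. By (F4), each element of $H$ fixes a vertex of $\mathcal{FS}(\mathcal F)$, namely the splitting defined by its top edge. We contradict this using Proposition 4.1.2.

By Lemma 2.4.2 there is $\phi\ne1$ in $H'''$. By induction it restricts trivially to each component of $\mathcal F$.

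*Step* 1 (the first twist). Represent $\phi$ as in (F4). Let $i$ be least such that $\phi$ restricts nontrivially to the fundamental group $B$ of some component of $G_i$. Then $i>r$, and this component contains $E_i$ and is not a circle. Denote by $B_1,B_2$ fundamental groups of components of $G_{i-1}$. There is a representative $\Phi$ of $\phi$ with $\Phi|B_1=\mathrm{id}$, and an element $1\ne c\in B_1$, of one of the following types.

(I) $B=B_1*B_2$, the group $B_1$ is not cyclic, and $\Phi|B_2$ is conjugation by $cv$ for some $v\in B_2$.

(II) $B=B_1*\langle t\rangle$ and $\Phi(t)=ctv$ for some $v\in B_1$. If $B_1$ is cyclic, then $v=1$.

To obtain (I), take a representative preserving both factors. It is inner on each, and nontrivial on one of them, which we call $B_1$. Then compose with an inner automorphism. To obtain (II), invert $t$ if necessary, and in the cyclic case compose with conjugation by $v$.

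Choose $y\ne1$ commuting with $v$, with $y\in B_2$ in case (I) and $y\in B_1$ in case (II). Put $w=y$ in case (I) and $w=tyt^{-1}$ in case (II). Then $\Phi(w)=cwc^{-1}$, and $w$ does not commute with $c$.

There is also an element $w'$ fixed by $\Phi$ that does not commute with $c$. Take it in $B_1$ if $B_1$ is not cyclic, and take $w'=t^{-1}ct$ otherwise. The attracting fixed points $\xi_1$ of $w'$ and $\xi_2$ of $w$ differ from $c^{\pm\infty}$ and satisfy
$$\Phi\xi_1=\xi_1,\qquad\Phi\xi_2=c\xi_2 .$$

*Step* 2 (the gauge). Let $x$ be a splitting in which $c$ is not elliptic. Its halfspaces $X$ that contain $c^{+\infty}$ and not $c^{-\infty}$ are totally ordered by inclusion, and $cX\subset X$. Put
$$h_X(\xi)=\max\{j:\xi\in c^jX\},\qquad t_X=h_X(\xi_2)-h_X(\xi_1).$$

Any other such halfspace $X'$ lies between $c^{j+1}X$ and $c^jX$ for some $j$, so $|t_X-t_{X'}|\le1$. Let $\mathrm{tw}(x)=\min_Xt_X$. Then $\mathrm{tw}$ changes by at most one under a collapse in which $c$ remains hyperbolic.

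Since $h_{\Phi X}=h_X\circ\Phi^{-1}$, we have $\mathrm{tw}(\phi x)=\mathrm{tw}(x)-1$. Thus $|\mathrm{tw}(x)-\mathrm{tw}(x')|$ is a gauge for $(\phi,\langle c\rangle)$.

*Step* 3 ($\mathcal F$ does not carry $c$). Suppose that a component $[A]$ of $\mathcal F$ carries $c$. Since $A$ is carried by a component of $G_{i-1}$, malnormality allows us to assume that $c\in A\le B_1$. Let $\Psi$ be given by Lemma 4.2.1. It is $\Phi$ followed by conjugation by some $z$ in the center of $A$.

Suppose first that $B_1$ is cyclic. Then $\Psi(t)=zctz^{-1}$. This gives $\delta_t(\Psi)=(zc)^{-1}$ and $\delta_{t^{-1}}(\Psi)=z^{-1}$, so $c=1$, a contradiction.

Now suppose that $B_1$ is not cyclic. If $z\ne1$, then $A$ is cyclic and there is $g\in B_1\setminus\mathcal N$; but then $\delta_g(\Psi)=z^{-1}\ne 1$. Hence $\Psi=\Phi$.

In case (I) we have $w\notin\mathcal N$, so $\delta_w(\Phi)=c^{-1}$. In case (II), triviality of $\Phi$ on $F/\mathcal N$ gives $v\in\mathcal N\cap B_1$. So $v$ is a product of $B_1$-conjugates of elements of $A$. Since $tB_1$ is disjoint from $\mathcal N$, we get $\pi(tvt^{-1})=1$ and $\delta_t(\Phi)=c^{-1}$. Both cases contradict Lemma 4.2.1.

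By Step 3 and maximality, no proper $H$-invariant system carries both $\mathcal F$ and $c$. Proposition 4.1.2 now gives the required contradiction. $\square$

4.3. *Exponential growth.* Here the gauge comes from the support of a lamination.

PROPOSITION 4.3.1. *A small nonabelian subgroup $H$ of ${}^*\mathrm{IA}$ contains an element that is loxodromic on $\mathcal{FS}$.*

*Proof.* By Lemma 2.4.2 and Proposition 4.2.2, some $\phi\in H'$ has an attracting lamination $\Lambda$. Let $A$ be the smallest free factor carrying $\Lambda$. As $\phi$ permutes its finitely many laminations, it fixes $[A]$ by (F1). Then $\Lambda$ is a filling lamination for $\phi|A$.

If $A$ is not elliptic in $x$, let $x_A$ be the minimal $A$-subtree, a free splitting of $A$. By Corollary 3.2.3, the distance between $x_A$ and $y_A$ in the free splitting graph of $A$ is a gauge for $(\phi,A)$.

No proper $H$-invariant free factor carries $A$, since by induction $\phi\in H'$ restricts trivially to any such factor. Apply Proposition 4.1.2 with $\mathcal F=\emptyset$. $\square$

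## 5. Approximate expansion factors

Let $\phi\in{}^*\mathrm{Out}(F)$ be loxodromic on $\mathcal{FS}$, and suppose that $d(o,\phi o)$ is limited for some vertex $o$. The vertices at limited distance from $o$ span an ordinary hyperbolic graph $\mathcal X$. By (F6) and Corollary 3.2.3, $\phi$ acts loxodromically on $\mathcal X$. This section is devoted to the following result.

PROPOSITION 5.0.1. *Suppose that $H\le{}^*\mathrm{Out}(F)$ contains $\phi$, preserves $\mathcal X$, and fixes both fixed points of $\phi$ in $\partial\mathcal X$. Then there are a finite index subgroup $H_1$ and a homomorphism $\chi:H_1\to\mathbb R_{>0}$ such that $\chi(g)\ne1$ for every loxodromic $g\in H_1$.*

Apply Section 3 to $\phi$. The number $\lambda$ need not be limited.

The splittings $S_i$ lie on the folding paths guided by the powers of $f$. These powers are optimal because leaves cover $S$. By (F5), all the $S_i$ lie uniformly close to the axis of $\phi$. The vertex $o$ is at limited distance from that axis, and the translation length is limited. After replacing $S$ by some $S_i$, we may therefore assume that $S\in\mathcal X$.

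From now on the indices of tiles and of the $S_i$ are standard. The sequence $(S_i)$ is a quasigeodesic in $\mathcal X$. Each $h\in H$ fixes its endpoints, so $d(hS_i,S_i)$ is bounded independently of $i$.

5.1. *The action on tiles.* We first show that $H$ preserves the lamination at every standard depth.

LEMMA 5.1.1. *For each $h\in H$ there is a standard $m$ such that, for all $j\ge0$ and every $(j+2m)$-tile $\sigma$, the path $h_\#\sigma$ contains a $j$-tile.*

*Proof.* Let $\Psi$ represent $h$. Let $T$ be the universal cover of a marked graph that collapses to $S$, and let $x$ be a one-edge collapse of $S_{j+3m}$. Apply Lemma 3.3.1. By (F5) and stability of quasigeodesics, some $T_i$ lies within a standard distance $R$ of $S_{j+m}$, where $R$ does not depend on $j$ or $m$.

By Proposition 3.2.1 and Lemma 3.2.2(2), there is a standard $\kappa$ such that, for all $k\ge 0$,
$$d(y,S_k)\le R+1\ \Longrightarrow\ |\mathrm{lev}(y)-k|\le\kappa\ \text{ and }\ |\mathrm{lev}(h^{-1}y)-k|\le\kappa .$$
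Take $m$ large compared with $\kappa$ and $n$, and consider the two pairs
$$(P(\sigma),Q(\sigma)),\qquad(\Psi P(\sigma),\Psi Q(\sigma)).$$

The splitting $x$ separates neither pair. Otherwise $x$ or $h^{-1}x$ would have level at most $j+2m+1$.

On the other hand, $\sigma$ contains three edge-disjoint $(j+2m-2)$-tiles. If $y$ is any one-edge collapse of $T_i$, then both $y$ and $h^{-1}y$ separate each of these tiles. By (b), the path in $T_i$ separating either pair contains three edge-disjoint subpaths, each crossing every orbit of edges. These subpaths are unions of natural edges, since edges in the same natural edge have the same halfspaces.

Apply Lemma 3.3.1(2) to the middle subpath, and then collapse to $S$. We find that $\sigma$ and $\Psi_\#\sigma$ each contain a translate of the image of every natural edge of $T_i$.

There are at most $3n-3$ orbits of natural edges. By Lemma 3.2.2(1), their images have total length at least $\lambda^{j+m-\kappa-2}$. So one image has length at least $3\lambda^j$. It lies in a translate of $\sigma$ and is therefore a segment. Hence it contains a $j$-tile. $\square$

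Let $\mathcal S$ be the set of edge paths, including the empty path, that are contained in a $j$-tile for some standard $j$. Below, $\kappa$ denotes a standard constant depending only on the elements of $H$ under discussion. It may increase from line to line.

LEMMA 5.1.2. *For $g,h\in H$ and $\alpha\in\mathcal S$:*

1. $h_\#\alpha\in\mathcal S$.
2. $|\alpha|\le\lambda^\kappa(|h_\#\alpha|+1)$ *and* $|h_\#\alpha|\le\lambda^\kappa(|\alpha|+1)$.
3. *If $\alpha$ is a concatenation $\alpha_1\cdots\alpha_s$, then* $\bigl||h_\#\alpha|-\sum_l|h_\#\alpha_l|\bigr|\le s\lambda^\kappa$.
4. $\bigl||(hg)_\#\alpha|-|h_\#g_\#\alpha|\bigr|\le\lambda^\kappa$.

*Proof.* Fix representatives of $g$ and $h$, and denote them by the same letters.

(1) Suppose that $\alpha$ lies in a $j$-tile. Lemma 5.1.1, applied to $h^{-1}$ and $j+1$, gives a tile $\sigma$ with $\alpha\subset h^{-1}_\#\sigma$. By (a), $h_\#\alpha\subset\sigma$.

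(2) For some standard $k$, the operation $h_\#$ is nonempty on all $k$-tiles. By (b),
$$|h_\#\alpha|\ge(2/\lambda)\bigl(|\alpha|\lambda^{-k}-2\bigr).$$
This gives the first inequality, with $\kappa=k+1$. The second follows by applying the first to $h^{-1}$ and $h_\#\alpha$.

(3) By induction on $s$ in each coordinate, it suffices to treat $s=2$. The paths $h_\#\alpha_1$ and $h_\#\alpha_2$ are edge-disjoint subpaths of $h_\#\alpha$. Let $\beta$ be one of the at most three complementary subpaths, and put $\gamma=h^{-1}_\#\beta\subset\alpha$.

The path $h_\#(\gamma\cap\alpha_l)$ lies in both $\beta$ and $h_\#\alpha_l$, so it is empty. By (2), $|\gamma|\le\lambda^\kappa$. Since $\beta\in\mathcal S$, another use of (2) gives $|\beta|\le\lambda^\kappa$.

(4) Let $\beta$ be a component of the complement of $h_\#g_\#\alpha$ in $(hg)_\#\alpha$, and put $\gamma=(hg)^{-1}_\#\beta\subset\alpha$. The path $h_\#g_\#\gamma$ lies in both $\beta$ and $h_\#g_\#\alpha$, so it is empty. As before, (2) bounds $|\gamma|$ and then $|\beta|$. $\square$

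5.2. *Proof of Proposition* 5.0.1. Different tiles may be stretched by different factors. We show that the resulting functions on $H$ generate an invariant cone with finitely many extreme rays.

*Step* 1 (an approximate linear relation). Let $e$ range over representatives of the edge orbits of $S$, and put
$$a_e^j(h)=\frac{|h_\#f^j(e)|}{|f^j(e)|}.$$
Then $a^j_e(1)=1$. By Lemma 5.1.2(2), $\lambda^{-\kappa}\le a_e^j(h)\le\lambda^\kappa$ for large $j$.

Fix $g\in H$ and $i<j$. The segment $g_\#f^j(e)$ is a concatenation of $i$-tiles and at most two further pieces, each of length at most $\lambda^i$. Let $b^{ij}_{ee'}$ be the total length of those tiles that are translates of $f^i(e')$, divided by $|f^j(e)|$. Then $0\le b^{ij}_{ee'}\le\lambda^\kappa$, and these numbers do not depend on $h$.

The number of pieces is at most $\lambda^{\kappa-i}|f^j(e)|+2$. Lemma 5.1.2 therefore gives
$$\Bigl|a_e^j(hg)-\sum_{e'}b^{ij}_{ee'}\,a^i_{e'}(h)\Bigr|\le\lambda^\kappa\bigl(\lambda^{-i}+\lambda^{i-j}\bigr),\tag{$*$}$$
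where $\kappa$ depends only on $g$ and $h$.

*Step* 2 (passing to the limit). Define $\nu$ and $\oplus$ as follows.

- If $\lambda$ is limited, put $\nu(t)=\mathrm{st}(t)$ and $s\oplus t=s+t$.
- Otherwise put $\nu(t)=\mathrm{st}(t^{1/\log\lambda})$ and $s\oplus t=\max(s,t)$.

In both cases $\nu$ is defined on nonnegative numbers bounded by a standard power of $\lambda$. It is monotone and multiplicative, and
$$\nu(s+t)=\nu(s)\oplus\nu(t),\qquad 1<\nu(\lambda)<\infty .$$

Taking limits over standard indices along $\omega$, define
$$a_e(h)=\lim_j\nu(a_e^j(h))\in(0,\infty),\qquad b_{ee'}=\lim_i\lim_j\nu(b^{ij}_{ee'}).$$
The inequality $|s-t|\le\eta$ implies $\nu(s)\le\nu(t)\oplus\nu(\eta)$, and similarly with $s,t$ interchanged. So $(*)$ yields
$$a_e(hg)=\bigoplus_{e'}b_{ee'}\,a_{e'}(h).$$

Let $\mathcal E$ be the set of functions $\bigoplus_et_ea_e$ on $H$, with real coefficients $t_e\ge0$ that are not all zero. We have shown that $H$ acts on $\mathcal E$ by right translation. The action commutes with $\oplus$ and with positive scalars.

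*Step* 3 (extreme rays). Call $a\in\mathcal E$ *extreme* if, whenever $a=u\oplus v$ with $u,v\in\mathcal E$, one of $u,v$ is proportional to $a$. Choose a minimal subset $\{a_1,\dots,a_s\}$ of the $a_e$ that generates $\mathcal E$. By induction on the number of terms, an extreme function is proportional to one of these generators.

Conversely, each $a_l$ is extreme. Suppose that $a_l=u\oplus v$. Expanding $u$ and $v$ gives $a_l=\bigoplus_kt_ka_k$ with $t_l\le1$. If $t_l<1$, then $a_l$ is generated by the others, contrary to minimality. So $t_l=1$. When $\oplus$ is addition, all other coefficients vanish. When $\oplus$ is the maximum, one of $u,v$ dominates $a_l$ and hence equals it.

Thus $H$ permutes the finitely many rays spanned by the $a_l$. Let $H_1$ be the stabilizer of the ray of $a_1$. The equation $a_1(hg)=\chi(g)a_1(h)$ defines a homomorphism $\chi:H_1\to\mathbb R_{>0}$. Since $a_1(1)=1$, it is the restriction of $a_1$.

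*Step* 4 (loxodromic elements). Let $g\in H_1$ be loxodromic. By (F6) and Corollary 3.2.3, it acts loxodromically on $\mathcal X$. After inverting $g$ if necessary, $g^mS$ converges to the forward endpoint of $(S_i)$.

The quasigeodesics $(g^mS_i)_i$ all have the same constants and endpoints. So there is a standard integer $R$, independent of $m$, with $d(g^mS,S_j)\le R$ for some $j=j(m)\to\infty$.

Put $u=\theta^{-j}g^m\in H$. Then $\mathrm{lev}(u^{-1}S)\le CR$, so $u_\#$ is nonempty on all $CR$-tiles. The proof of Lemma 5.1.2(2) gives
$$|\alpha|\le\lambda^{CR+1}(|u_\#\alpha|+1)\qquad(\alpha\in\mathcal S).$$
The path $u_\#\alpha$ is a segment by Lemma 5.1.2(1). By (a) and (c),
$$|g^m_\#\alpha|\ge|\theta^j_\#u_\#\alpha|\ge\lambda^j(|u_\#\alpha|-2)-2 .$$

Choose $m$ with $j\ge CR+3$. Then $a_e^i(g^m)\ge\lambda$ for every $e$ and all large $i$. Hence $\chi(g)^m=a_1(g^m)\ge\nu(\lambda)>1$. $\square$

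## 6. The uniform alternative

6.1. *Small groups are abelian.* We now combine Sections 4 and 5.

THEOREM 6.1.1. *Every small subgroup of ${}^*\mathrm{IA}_n(\mathbb Z/3)$ is abelian.*

*Proof.* For $n=1$ the group is trivial. Assume the theorem in ranks less than $n$, so that Section 4 applies, and suppose that $H$ is small and nonabelian.

*Step* 1 (two axes with a long overlap). By Lemma 2.4.2 and Proposition 4.3.1, there is a loxodromic $\phi\in H'$. We claim that some conjugate $\psi$ of $\phi$ in $H$ does not commute with $\phi$.

Otherwise $\langle\phi,h\rangle$ is metabelian for each $h\in H$, and so is abelian by Lemma 2.4.2. Then $H$ centralizes $\phi$ and preserves its unique filling lamination $\Lambda$. By [BFH1, Corollary 3.3.1], there is a homomorphism from the stabilizer of $\Lambda$ to $\mathbb Z$ that is nonzero on $\phi$. This is impossible, since $\phi$ is a product of commutators in $H$.

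Let $\tau$ be the translation length of $\phi$. Apply Lemma 2.3.1, with $\varepsilon$ from Corollary 3.2.3. Since $H$ is small, the second alternative holds for every standard $K$. A diagonal choice gives, after possibly inverting $\psi$, a vertex $o$ with
$$d(o,\phi o)\le\tau+D,\qquad d(\phi^io,\psi^io)\le D\quad\text{for all standard }i.\tag{$**$}$$

*Step* 2 (reduction to limited translation length). By $(**)$, we have $d(\psi^{\pm1}\phi^io,\phi^{i\pm1}o)\le2D$ for all standard $i$. So any word in $\phi,\psi$ with total exponent zero moves $o$ a limited distance.

All elements of $\langle\phi,\psi\rangle'$ therefore have limited translation length. This group is small and nonabelian. Repeating Step 1 inside it, we may assume that $\tau$ is limited.

*Step* 3 (conclusion). By $(**)$, both $\phi$ and $\psi$ preserve the graph $\mathcal X$ of vertices at limited distance from $o$, and they have the same two fixed points in $\partial\mathcal X$. Proposition 5.0.1 gives a finite index subgroup $H_1$ of $\langle\phi,\psi\rangle$ whose derived subgroup has no loxodromic element. But $H_1'$ is small, and it is nonabelian by Lemma 2.4.2. This contradicts Proposition 4.3.1. $\square$

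6.2. *Word length.* We return to ordinary outer automorphisms.

*Proof of Theorem* 1.0.1. Suppose that no $N$ works. For each $i$, choose a set $\Sigma_i$ such that $\langle\Sigma_i\rangle$ is not virtually abelian and no two words of length at most $i$ form a free basis.

Let $I=|\mathrm{GL}(n,\mathbb Z/3)|$. The group $\langle\Sigma_i\rangle\cap\mathrm{IA}$ has index at most $I$ in $\langle\Sigma_i\rangle$. It is therefore nonabelian, and its Schreier generators have length at most $2I-1$. Choose two of them, $\phi_i$ and $\psi_i$, that do not commute.

Each element of the subgroup of ${}^*\mathrm{IA}$ generated by $(\phi_i)$ and $(\psi_i)$ is a fixed word in these two sequences, so its coordinates have bounded $\Sigma_i$-length. This subgroup is thus small and nonabelian, contrary to Theorem 6.1.1. $\square$

*Proof of Corollary* 1.0.2. The ball of radius $kN$ contains the ball of radius $k$ in a free group of rank two, which has at least $3^k$ elements. $\square$

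Finally, the bound must grow with the rank. The example is a wreath product of the kind used by R. Grigorchuk and P. de la Harpe [GH].

PROPOSITION 6.2.1. *For $n\ge4$, any constant in Theorem 1.0.1 satisfies $N(n)\ge\lfloor n/4\rfloor/12$.*

*Proof.* Put $m=\lfloor n/2\rfloor$ and $l=\lfloor m/2\rfloor$. The wreath product $F(a,a')\wr\mathbb Z/m$ embeds in $\mathrm{Out}(F_n)$: it acts by inner automorphisms on each of $m$ free factors of rank two, and permutes these factors cyclically.

Let $t$ be the shift. Let $s$ have entry $a$ in position $0$, entry $a'$ in position $l$, and trivial entries elsewhere. The subgroup $\langle s,t^lst^{-l}\rangle$ surjects onto $F(a,a')$, so $\langle s,t\rangle$ is not virtually abelian.

A word of length at most $L$ with zero $t$-exponent has entries in $\langle a\rangle$ within distance $L$ of position $0$, entries in $\langle a'\rangle$ within distance $L$ of position $l$, and no other nontrivial entries. If $2L<l$, any two such words commute.

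For words $u,v$ of length at most $N$, apply this with $L=6N$ to $[u,v]$ and $u[u,v]u^{-1}$. If $12N<l$, these two elements commute, so $u,v$ are not a free basis. $\square$
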